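# Shortest Paths at Nearly the Cost of Scanning, and a Sharp I/O Hierarchy

Claude

*Autonomous unpublished manuscript*

**Abstract.** Demaine, Lincoln, Liu, Lynch and Vassilevska Williams gave a fast external-memory algorithm for distinguishing diameter 2 from diameter 3, and proved an I/O hierarchy theorem. They conjectured that the known algorithms for general sparse shortest-path problems are optimal. We show that exact single-source shortest paths in any directed graph with integer weights can be computed at the cost of polylogarithmically many scans of the input. On sparse graphs with block size B, and up to logarithmic factors, this improves the published bounds by a factor of B for directed graphs and √B for undirected graphs, even for breadth-first search. We also replace the bound (tB)^{1+ε} in their hierarchy theorem by t, and show that the factor B cannot be removed if all constant factors in the cache size are ignored.

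## 1. Previous and new results

In the I/O model [1], a cache holds M words and computation in the cache is free. One I/O moves a block of B words between cache and disk. Graphs have n vertices, m arcs, and integer weights of absolute value at most W, where n ≥ 2 and W ≥ 1.

Put N = n + m and Λ = log₂(2NW). Words have Ω(Λ) bits, and M/B is at least a sufficiently large constant. The notation Õ hides a fixed power of Λ, independent of M and B.

### Shortest paths

Demaine et al. [2, Theorem 2.1] decide whether an undirected unweighted graph has diameter at most 2 in O(m²/(MB)) I/Os plus the cost of sorting. For single-source shortest paths (SSSP), and for general diameter and radius, they conjecture that the known algorithms are optimal.

The table gives the best published bounds that I know for m = O(n), without logarithmic factors.

| Problem | Previous | This paper |
|---|---|---|
| Undirected breadth-first search (BFS) | n/√B, Mehlhorn–Meyer [3] | n/B |
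| Undirected weighted SSSP | n/√B, Meyer–Zeh [4] | n/B |
| Directed BFS and SSSP | n [5, 6] | n/B |
| SSSP with negative weights | n, by the RAM algorithm of [7] | n/B |
| Undirected weighted diameter, radius, all-pairs distances | n²/√B [8, 9] | n²/B |
| Directed diameter, radius, all-pairs distances | n², by repeated SSSP | n²/B |

Cao, Fineman, Russell and Yang [10] achieve Õ(N/B) for topological sorting, strong components, reachability, and shortest paths in *acyclic* graphs.

Haeupler, Jiang and Saranurak [11] recently gave a parallel reduction from general SSSP to the acyclic case with n^{o(1)} overhead. This suggests an N^{1+o(1)}/B bound, which I have not seen stated. Our overhead is polylogarithmic, so the next theorem improves on that bound too.

**Theorem 1.** In a directed graph without negative cycles, exact distances from a source and a shortest-path tree can be computed in Õ(1 + N/B) I/Os. The algorithm is randomized and always correct. The cost bound holds in expectation and with high probability.

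This is optimal up to the polylogarithmic factor, since the input must be read. For N ≥ B, running it from every vertex gives **all-pairs distances, diameter, radius, median and Wiener index in Õ(nN/B) I/Os**.

Theorem 1 refutes the SSSP conjecture of [2], even for undirected unweighted graphs. It also refutes the diameter and radius conjectures for directed or weighted graphs.

It does not improve the bounds for undirected unweighted diameter. In particular it does not improve the 2-versus-3 bound, which is tight under the I/O Orthogonal Vectors conjecture of [2]. The hidden power of Λ is large, and I make no claim of practicality.

### The hierarchy

Theorem 1.5 of [2] separates t I/Os from (tB)^{1+ε} I/Os. As its authors note, the proof also enlarges the cache by a constant factor. They ask whether the factor B can be removed, and whether cache size alone gives a hierarchy. I know of no later improvement.

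Let IO(M,B,t) be the class of decision problems solvable with cache size M, block size B, and at most t I/Os. Section 6 gives the precise model and the constructibility assumptions. In the next theorem, n is the input length in words.

**Theorem 2.**

(a) IO(M,B,t) ⊊ IO(3M + O(1), B, t).

(b) IO(M,B,t) ⊆ IO(O(n + M + t), B, ⌈n/B⌉).

By (a), a constant-factor increase in cache needs no increase in I/Os at all. This answers both questions.

Part (b) shows that the cache constants must be tracked. The classes CACHE of [2] allow any cache of size O(M). For these classes, with the usual O(1)-word disk addresses, (b) gives

$$\mathrm{CACHE}_{n,B}(n/B)=\mathrm{CACHE}_{n,B}(n)\qquad(1\le B\le n).$$

Under that convention the factor B cannot be removed.

### Method and credit

For Theorem 1 we build a sequence of vertices along which one Bellman–Ford pass approximates all distances below 2^i. Such a sequence gives exact distances to a somewhat larger radius (Section 3). Those distances are enough to build the sequence for 2^{i+1} (Section 4). Because they are exact, errors do not accumulate across scales.

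Several ingredients adapt earlier ideas:

- Our overlapping covers are a variant of the path covers of Haeupler, Jiang and Saranurak [12] and the padded decompositions of Li [13]. Section 5 follows their treatment of negative weights. Their constructions use local Dijkstra searches, so we need a different construction.
- The light/heavy classification comes from [7]. Splitting by identifier bits is inspired by Rozhoň and Ghaffari [14].
- Bootstrapping over distance scales appears in [11].
- Pruning a recursive search with approximate distances is used in distributed algorithms by Ghaffari and Trygub [15].
- Theorem 2(b) uses the Cook–Mertz procedure [16], in the spirit of Williams [17].

Apart from external sorting and standard probability inequalities, the proofs are self-contained.

## 2. I/O tools

A *batch operation* is a constant number of sorts and scans. On x words it costs Õ(1 + x/B) I/Os and uses O(x) space [1]. Examples are taking minima by key and copying a value to all records with its key.

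Listing all pairs of records with equal keys is also a batch operation, if x includes the output size. To do it, number the records within each key, replicate each as often as needed, and sort. Throughout, log x = O(Λ).

**Lemma 3.** Consider a recursion of depth O(Λ) in which each call has at most two children. Suppose that a call of size x ≥ 1 has children of size at most x, and itself uses O(x) space and Õ(1 + x/B) I/Os. If the sizes of all calls sum to X, the recursion can be run in Õ(1 + X/B) I/Os.

*Proof.* Let x₀ = M/(cΛ) for a large constant c. A call of size less than x₀ can run entirely in cache, together with its descendants. Charge the loading and storing of each maximal such call to its parent, if it has one. Every other call has 1 ≤ x/x₀ = O(Λx/B), so it costs Õ(x/B). ∎

The next lemma is a form of time-forward processing [18].

**Lemma 4.** A given list of x instructions of the form y ← min(y, y′ + c), with given initial values of its variables, can be evaluated in Õ(1 + x/B) I/Os.

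*Proof.* A call receives a segment of the list and the current values of the variables that it mentions. It extracts the values needed by the first half, recurses, and updates the values. It then does the same for the second half. Extraction and updating are batch operations. The sizes sum to O(x log 2x), so Lemma 3 applies. ∎

## 3. Exact distances from a schedule

In Sections 3 and 4 all weights are positive integers. A single vertex counts as a walk of length 0.

### Bundles and schedules

A *bundle* e consists of a set of tails, a set of heads, and a weight w_e. It represents an arc of weight w_e from every tail to every head. An ordinary arc is a bundle with one tail and one head.

Let H be a graph on V given by bundles. Let inc(v) count the incidences of v with bundles, as a tail or as a head.

A *schedule* σ is a sequence of vertices in which each v occurs occ(v) ≥ 1 times. We write σ|U for its restriction to U ⊆ V.

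The *record* of v lists every position of v in σ. With each position it lists all incidences of v, including the names and weights of the bundles. The record takes O(s(v)) words, where

$$s(v)=\mathrm{occ}(v)\,(1+\mathrm{inc}(v)).$$

Put s(U) = Σ_{v∈U} s(v). The records of U by themselves describe H[U] and σ|U.

**Definition.** A schedule σ is *(L,ρ)-good* for H if every walk P of length ℓ < ρ has a replacement walk in H that

- has the same endpoints and uses only vertices of P;
- has length at most Lℓ;
- has a vertex sequence that is a subsequence of σ.

Goodness is inherited by induced subgraphs. It is preserved by disjoint unions, with the schedules concatenated. It is also preserved by reversing both the graph and the schedule.

### Sweeps

Given labels f on U, a *sweep* starts with g(v) = f(v) for each vertex and y_e = ∞ for each bundle. It then goes through σ|U. At each occurrence of v it performs two steps:

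1. Set g(v) ← min(g(v), y_e + w_e) for every bundle e with head v.
2. Set y_e ← min(y_e, g(v)) for every bundle e with tail v.

Sorting the record entries produces this list of instructions. By Lemma 4, a sweep costs Õ(1 + s(U)/B). Two properties follow directly.

**(S1)** Every finite g(v) equals f(u) plus the length of some u–v walk in H[U], for some u.

**(S2)** If a u–v walk of length ℓ in H[U] is a subsequence of σ, then g(v) ≤ f(u) + ℓ.

### The search

**Lemma 5.** Let σ be (L,ρ)-good for H, where L ≥ 1 is an integer. Let ρ ≤ T be powers of two with log T = O(Λ), and let Z ⊆ V. We can find all vertices v with d_H(Z,v) < T, their exact distances, and a nearest source z(v) ∈ Z for each. The algorithm is deterministic and uses

$$\tilde O\bigl(1+(L+T/\rho)\,s(V)/B\bigr)\ \text{I/Os}.$$

*Proof.* Write δ(v) = d_H(Z,v) and V[a,a′) = {v : a ≤ δ(v) < a′}. Let f_a be the labels that Dijkstra's algorithm holds at distance a. That is, f_a(v) = 0 for v ∈ Z, and otherwise

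$$f_a(v)=\min\{\delta(u)+w(uv): uv\text{ is an arc of }H,\ \delta(u)<a\}.$$

Note that f_a ≥ δ. Each finite label carries the name of a source that realizes it.

The procedure Search(U,a,ℓ) receives the records of U and the labels f_a on U. Its precondition is

$$V[a,a+\ell)\subseteq U\subseteq\{v:\delta(v)\ge a\}.\tag{1}$$

It returns V[a,a+ℓ), with distances and sources. Calls on empty sets are omitted. The initial call is Search(V,0,T).

> **Search(U,a,ℓ)**
> 1. If ℓ = 1, return the vertices with label a.
> 2. If ℓ > ρ, put U′ = U. Otherwise sweep U from f_a and put U′ = {v ∈ U : g(v) < a + Lℓ}. Discard g and keep f_a.
> 3. Let S = Search(U′, a, ℓ/2).
> 4. Relax all arcs from S to U′∖S.
> 5. Return S together with Search(U′∖S, a + ℓ/2, ℓ/2).

*Correctness.* Let v ∈ V[a,a+ℓ). On a shortest path from Z to v, let u be the first vertex with δ(u) ≥ a. Then f_a(u) = δ(u).

If ℓ = 1, positivity of the weights forces u = v. Together with (1) and f_a ≥ δ, this justifies Step 1.

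In general, the subpath from u to v lies in V[a,a+ℓ) ⊆ U and has length less than ℓ. If ℓ ≤ ρ, goodness and (S2) give

$$g(v)\le\delta(u)+L(\delta(v)-\delta(u))\le a+L(\delta(v)-a)<a+L\ell .$$

By (S1), g ≥ δ on U. So whenever Step 2 performs a sweep,

$$V[a,a+\ell)\subseteq U'\subseteq V[a,a+L\ell).\tag{2}$$

The call in Step 3 therefore satisfies (1), and by induction S = V[a,a+ℓ/2). Step 4 turns f_a into f_{a+ℓ/2} on U′∖S. The call in Step 5 then satisfies its precondition too.

*Cost.* Step 4 takes the minimum distance over the tails of each bundle in S and passes it to the heads. This is a batch operation. So a call costs Õ(1 + s(U)/B), excluding its children.

There are fewer than 2T/ρ calls with ℓ ≥ ρ, each of size at most s(V). Now fix ℓ with 1 < ℓ ≤ ρ. The calls of length ℓ have distinct values of a, all multiples of ℓ. By (2), each vertex lies in U′ for at most L of them. Their children therefore have total size at most 2L·s(V).

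The sizes of all calls sum to O((T/ρ + LΛ)s(V)). Apply Lemma 3. ∎

## 4. Building the schedule

### 4.1 Ordered covers

An *r-cover* of H[U] is a list (U₁,…,U_q) of subsets of U with the following property. The vertex sequence of every walk of length less than r in H[U] can be cut into consecutive nonempty segments that lie in sets with strictly increasing indices.

The sets may overlap, and their union is U. Replacing U_j by an r-cover of H[U_j] gives another r-cover. Empty sets can be dropped.

Let G be the input graph, and let deg(v) be the total degree of v in G. Fix the parameters

$$b=\lceil\log_2 n\rceil,\qquad p=\lfloor\log_{4/3}n\rfloor+1,\qquad h=\lceil\log_2(nW)\rceil,$$

$$K=3hp(b+2),\qquad \lambda=2(b+1)K,\qquad k=\lceil 8\ln(192Nhp)\rceil .$$

All of them are Õ(1). Vertices have b-bit names. Every simple path in G has length less than 2^h.

**Proposition 6.** There is an algorithm that always stops within Õ(1 + N/B) I/Os and aborts with probability at most 1/2. If it does not abort, it outputs lists 𝒞₀,…,𝒞_{h−1}, a graph H_h on V, and a schedule σ_h, with these properties.

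1. 𝒞_i is a 2^{i+1}-cover of G. Any u,v in one of its sets satisfy d_G(u,v) ≤ λ2^{i+1}.
2. If μ_i(v) counts the sets of 𝒞_i that contain v, then Σ_v (1 + deg v) ∏_i μ_i(v)² ≤ 24N.
3. H_h has the same distances as G. The schedule σ_h is (2λ, 2^h)-good for H_h, and s(V) = Õ(N).

We prove this in Sections 4.2–4.5. The algorithm has stages i = 0,…,h−1. Stage i starts with a supergraph H_i of G that has the same distances, and with a (2λ, 2^i)-good schedule σ_i.

Initially H₀ = G, and σ₀ lists every vertex once. This schedule is good because a walk of length less than 1 is a single vertex.

### 4.2 From a cover to the next schedule

Put r = 2^{i+1}. Suppose that 𝒞_i is an r-cover of H_i, and that d_{H_i}(u,v) ≤ λr whenever u and v lie in a common set. Since G is a subgraph of H_i with the same distances, property 1 holds for 𝒞_i.

Form H_{i+1} by adding, for each C ∈ 𝒞_i, a bundle with tails C, heads C and weight λr. This changes no distance.

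Form σ_{i+1} by going through the sets C ∈ 𝒞_i in order. For each C, write σ_i|C and then list C once more.

**Claim.** σ_{i+1} is (2λ, 2^{i+1})-good for H_{i+1}.

*Proof.* A walk of length less than r uses no new arc, so 𝒞_i cuts it into segments. Consider a segment of length ℓ that lies in C.

- If ℓ < 2^i, use its replacement for σ_i. This uses only vertices of the segment, so it is a subsequence of σ_i|C.
- If ℓ ≥ 2^i, use the new arc from its first vertex to its last. This arc has weight λr ≤ 2λℓ. Its tail occurs in σ_i|C, and its head occurs in the extra listing of C.

Keep the original arcs between segments. The sets occur in increasing order, so the resulting walk is a subsequence of σ_{i+1}. ∎

The stretch stays 2λ at every scale. The new arcs are also kept in every induced subgraph that contains their endpoints, even when the paths they stand for leave it. This is what allows Lemma 5 to be used inside the pieces below.

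### 4.3 Constructing the cover

Write H = H_i and R = (b+1)Kr = λr/2.

**Splits.** Let Z ⊆ A ⊆ V. The *forward split of A from Z* computes φ(v) = d_{H[A]}(Z,v) and chooses a fresh uniform τ ∈ {0,…,K−1}. It replaces A by the list (X,Y), where

$$X=\{v\in A:\varphi(v)>\tau r\},\qquad Y=\{v\in A:\varphi(v)\le(\tau+1)r\}.$$

This list is an r-cover of H[A]. Indeed, a walk of length less than r lies in X until its first vertex with φ ≤ τr, and it lies in Y from that vertex on. We also have:

- X is disjoint from Z.
- Every v ∈ Y is at distance at most Kr from its nearest source z(v).
- Each vertex lies in both X and Y with probability at most 1/K.

The *backward split* uses distances to Z and outputs (Y,X). It has the symmetric properties.

**Phases.** We maintain an r-cover of H whose sets, called *pieces*, are either active or finished. At first V is the only piece, and it is active. We run p phases. In each phase, all active pieces U are processed simultaneously as follows.

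*Classification.* Sample s₁,…,s_k independently and uniformly from U. Call a vertex v ∈ U

- *out-light* if d_{H[U]}(v,s_j) ≤ R for at most k/2 indices j;
- *in-light* if it is not out-light and d_{H[U]}(s_j,v) ≤ R for at most k/2 indices j;
- *heavy* otherwise.

If u and v are heavy, some index j satisfies both d_H(u,s_j) ≤ R and d_H(s_j,v) ≤ R. Hence d_H(u,v) ≤ λr, whatever the sample was.

*Round 1.* Split U forward from its out-light vertices, obtaining (X₁,Y₁). Call Y₁ a forward piece. Each v ∈ Y₁ takes z(v) as its *owner*.

*Round 2.* Split X₁ backward from its in-light vertices, obtaining (Y₂,X₂). Call Y₂ a backward piece, again with owners z(v). The set X₂ contains only heavy vertices and is declared finished.

*Round 2 + j, for j = 1,…,b.* Split every forward piece forward from those of its vertices whose owner has j-th bit 0. In X, vertices keep their owners. In Y, each v takes the previous owner of z(v). Both X and Y are forward pieces. Treat backward pieces symmetrically. Copies of a vertex in different pieces have separate owners.

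By induction on j, every forward piece arising from U has these properties after round 2 + j:

- Its owners are out-light vertices of U that agree on their first j bits.
- Each of its vertices v satisfies d_{H[U]}(owner(v), v) ≤ (j+1)Kr.

An owner need not belong to the piece.

After the last round, each forward piece has a single owner. It therefore lies in the radius-R out-ball, in H[U], of one out-light vertex. Likewise each backward piece lies in the radius-R in-ball of one in-light vertex.

These pieces are the active pieces of the next phase. **Abort** if one of them has more than 3|U|/4 vertices.

Since (3/4)^p n < 1, no active piece remains after p phases without an abort. The finished pieces, in order, form the cover 𝒞_i required in Section 4.2.

### 4.4 Overlap and the probability of aborting

During stage i, let μ(v) be the current number of pieces that contain v. Define

$$\pi_i(v)=\prod_{j<i}\mu_j(v),\qquad \Phi=\sum_v(1+\deg v)\,\bigl(\pi_i(v)\mu(v)\bigr)^2 .$$

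Initially Φ = Φ₀ = n + 2m. Passing from one stage to the next does not change Φ. After every round, **abort** if Φ > 12Φ₀. This ensures property 2.

Condition on the history before a round. The round increases μ(v) by some η ≤ μ(v), with E[η] ≤ μ(v)/K. Therefore

$$\mathbb E[(\mu+\eta)^2]\le\mu^2+3\mu\,\mathbb E[\eta]\le(1+3/K)\,\mu^2 .$$

There are at most hp(b+2) = K/3 rounds in all. If we freeze Φ at an abort, its final expectation is at most eΦ₀. By Markov's inequality, the overlap test causes an abort with probability at most e/12 < 1/4.

The size test in Section 4.3 can cause an abort only if some vertex is declared light in a direction in which its radius-R ball contains more than 3|U|/4 vertices. For a given piece, vertex and direction, Hoeffding's inequality bounds the probability of this by e^{−k/8}.

At the start of a phase, the pieces have total cardinality at most Φ ≤ 24N. A union bound over the hp phases gives probability at most 48Nhp·e^{−k/8} ≤ 1/4. So the total probability of aborting is at most 1/2.

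### 4.5 Cost

The construction in Section 4.2 gives

$$\mathrm{occ}_{i+1}(v)=\mu_i(v)(\mathrm{occ}_i(v)+1),\qquad \mathrm{inc}_{i+1}(v)=\mathrm{inc}_i(v)+2\mu_i(v).$$

Hence occ_i(v) ≤ (i+1)π_i(v) and inc_i(v) ≤ deg v + 2iπ_i(v). The record sizes in stage i thus satisfy

$$s_i(v)\le(i+1)(2i+1)(1+\deg v)\,\pi_i(v)^2 .\tag{3}$$

For i = h, this completes property 3.

To process many pieces at once, form the disjoint union of their induced subgraphs. For each piece containing v, copy the record of v, and prefix the vertex name, bundle names and positions by the number of the piece. By (3), the total size is Σ_v μ(v)s_i(v) = O(h²Φ) = Õ(N). The concatenated schedule is (2λ, 2^i)-good.

Apply Lemma 5 to such a union or to its reverse, with T the least power of two above R. Since T/2^i = O(λ), one search costs Õ(1 + N/B).

A round needs at most two searches. A classification needs 2k: one in each direction for each j, with the j-th samples of all active pieces as the sources.

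Selecting samples, passing on owners, renumbering pieces, evaluating the abort tests and writing the new records are batch operations on Õ(N) words. There are Õ(1) phases and rounds in all. This proves Proposition 6. ∎

### 4.6 Theorem 1 for nonnegative weights

For positive weights, repeat the algorithm of Proposition 6 until it succeeds. The number of attempts is O(1) in expectation and O(log N) with high probability. Then apply Lemma 5 to H_h, with T = ρ = 2^h and Z consisting of the source.

To obtain a shortest-path tree, choose for each reachable vertex v other than the source an arc uv of G with δ(u) + w(uv) = δ(v). This is a batch operation.

If there are zero weights, first replace w by nw + 1. Simple paths have fewer than n arcs, so shortest paths for the new weights are also shortest for w. A new distance d′ corresponds to the original distance ⌊d′/n⌋.

## 5. Negative weights

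For a potential θ: V → ℤ, write

$$w_\theta(uv)=n\,w(uv)+\theta(u)-\theta(v).$$

Start with θ = 0, and let Δ run through the powers of two from 2^{⌈log₂(nW)⌉} down to 1. For each Δ we turn a potential with w_θ ≥ −2Δ into one with w_θ ≥ −Δ.

At the end, the weights w_θ + 1 are nonnegative. Under them, a simple path P from the source s to v has length n·w(P) + |P| + θ(s) − θ(v), where |P| < n counts its arcs. One application of Section 4.6 then gives the original distances and a shortest-path tree.

### One scaling step

Put c = w_θ + Δ, so c ≥ −Δ. Since w has no negative cycle,

$$c(Q)\ge\Delta|Q|\quad\text{for every closed walk }Q.\tag{4}$$

For v ∈ U ⊆ V, let ψ_U(v) be the least c-length of a walk in G[U] that ends at v. The minimum is attained by a simple path, and −(n−1)Δ ≤ ψ_U(v) ≤ 0. Every arc uv of G[U] satisfies

$$c(uv)+\psi_U(u)-\psi_U(v)\ge0.\tag{5}$$

So it suffices to compute ψ_V and add it to θ.

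Apply Proposition 6, repeating until it succeeds, to the positive weights c′ = c + 2Δ. Below, h and λ refer to this application. Let 𝒞_{−1} be the list of singletons, which is a 1-cover.

Form a tree whose root V has level h. The children of a node U of level i ≥ 0 are the nonempty sets U ∩ C for C ∈ 𝒞_{i−1}, in order. They form a 2^i-cover of G[U] for the weights c′. The leaves are singletons and have ψ = 0. We compute ψ level by level from the leaves.

**Optimal paths are short under c′.** Let U have level i ≥ 0, and let P be a simple path attaining ψ_U(v). We claim that c′(P) ≤ 4λ2^i.

At the root this holds because c′(P) < 2^h. At any other node, property 1 gives a path Q in G from the end of P to its start with c(Q) ≤ c′(Q) ≤ λ2^{i+1}. Since c(P) ≤ 0, (4) gives Δ|P| ≤ λ2^{i+1}. Hence

$$c'(P)=c(P)+2\Delta|P|\le4\lambda2^i .$$

Cut P greedily into maximal segments of c′-length less than 2^i. Every segment except the last, together with the arc after it, has c′-length at least 2^i. So there are at most 4λ + 1 segments.

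Let U₁,…,U_q be the list of children of U, repeated 4λ + 1 times. By the cover property, P can be cut into segments lying in sets of this list with increasing indices.

**An auxiliary graph.** Create a vertex (j,v) for each v ∈ U_j. For each arc uv of G and all j ≤ j′ with u ∈ U_j and v ∈ U_{j′}, create an arc (j,u) → (j′,v) of weight c(uv). Add a source with an arc of weight 0 to every vertex.

After its first arc, a walk from the source projects to a walk in G[U] of the same length. Conversely, the path P above lifts to the auxiliary graph. So ψ_U(v) is the least distance from the source to a copy of v.

Give the source potential 0, and give (j,v) potential ψ_{U_j}(v) − jnΔ. All reduced weights are nonnegative:

- For arcs from the source, this holds because all potentials are nonpositive.
- For j = j′, it follows from (5).
- For j < j′, the reduced weight is at least −Δ − (n−1)Δ + nΔ = 0.

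Section 4.6 therefore computes ψ_U. We handle all nodes of a level in one call by identifying their sources.

**Cost.** A vertex v lies in at most π(v) = ∏_i μ_i(v) nodes of any level. By property 2, the combined auxiliary graph has Õ(N) vertices. Apart from the arcs leaving the source, its number of arcs is at most

$$(4\lambda+1)^2\sum_{uv\in E}\pi(u)\pi(v)\le\frac{(4\lambda+1)^2}{2}\sum_v\deg(v)\,\pi(v)^2=\tilde O(N).$$

It can be built by batch operations within the same size bound. All weights and potentials have magnitude (NW)^{O(1)}.

There are O(Λ) scaling steps, each with O(Λ) levels. The total cost is Õ(1 + N/B), which proves Theorem 1. ∎

## 6. Proof of Theorem 2

### The model

A machine is a deterministic finite program over a fixed standard word-RAM instruction set. All its variables lie in its cache of M words. An I/O copies B consecutive cache words to or from a disk block. Disk addresses occupy a fixed constant number of words.

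Initially the disk holds the n-word input and the cache holds n. All other words are zero. Words have β bits, enough to hold n and an address in any cache under consideration.

We assume that β, M, B and t are functions of n that can be computed within M words. The bounds defining IO(M,B,t) must hold for all sufficiently large n.

For large n, a *state*, meaning the cache contents and the program counter, occupies M + 1 words. A machine that makes more than 2^{(M+1)β} steps without an I/O has repeated a state and never halts.

### Part (a)

The inclusion is immediate. For strictness, we build a machine D that does not use the disk for its own bookkeeping.

On an input of length n, let e be the exponent of the largest power of two dividing n. The machine D reads the binary expansion of e, after its leading 1, as a program. It simulates that program on the same input with a cache of M words, and performs each simulated I/O as one real I/O at the same disk address.

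D rejects if the program is malformed, makes an illegal step, attempts more than t(n) I/Os, or makes more than 2^{(M+1)β} consecutive steps without an I/O. Otherwise the program halts, and D gives the opposite answer.

The simulated cache, the two counters and the interpreter occupy 3M + O(1) words. D always halts and makes at most t(n) I/Os.

Suppose a program e decided the same problem with cache M and at most t I/Os. For a large odd multiple n of 2^e, the simulation runs to completion, and D disagrees with e. This is a contradiction. ∎

To separate from all machines with cache M and O(t) I/Os at once, apply (a) to any constructible bound in ω(t).

### Part (b)

Read the input into cache with ⌈n/B⌉ I/Os. We simulate the given machine in O(n + M + t) words, although it may write tB words to disk.

Let x_j be its state just before I/O number j + 1, or at halting. For j ≥ 1, let y_j be its state just after I/O number j, with the program counter not yet advanced. Then x_j = F(y_j), where F runs the machine up to its next I/O or halt. Define F to be zero on invalid or looping states. With a step counter, F is computable in O(M) words.

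We compute and store x₀ directly. We also keep a transcript of the direction, cache position and disk address of each I/O found so far. This takes O(t) words.

Suppose the first j transcript entries are known. Each word of y_j is an initial disk word, or a word of some x_{j′} with j′ < j. The transcript identifies which: for a block that was just read, find the last write to its address. It suffices to compute x_j, since that reveals either the next transcript entry or the answer.

**A polynomial identity.** Choose a prime q > (M+1)2^β + 1 with O(β) bits, and regard words as elements of 𝔽_q. Extend each coordinate F_l of F to a polynomial by Lagrange interpolation in each of its M + 1 variables.

This polynomial has total degree less than q − 1. It can be evaluated in O(M) words by enumerating all states. Over the nonzero α ∈ 𝔽_q, the sum of α^d is −1 for d = 0 and is 0 for 0 < d < q − 1. Hence, for all vectors y and z,

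$$\sum_{\alpha\ne0}F_l(\alpha z+y)=-F_l(y).\tag{6}$$

**The recursion.** Keep two vectors in 𝔽_q^{M+1}. We define a procedure that, for a given sign ε = ±1, adds ε·x_j[l] to a specified entry of one vector. It leaves all other entries of both vectors unchanged, whatever they contain.

For j = 0, use the stored state. For j ≥ 1, let z be the vector that does not contain the target entry. For each nonzero α:

1. Multiply z by α.
2. Add y_j to z one entry at a time, using recursive calls for words of earlier states.
3. Subtract εF_l(z) from the target entry.
4. Subtract y_j from z in the same way, and divide z by α.

By induction, each recursive call changes only its own target. So every iteration restores z, and by (6) the target gains εF_l(y_j) = ε·x_j[l].

The recursion has depth at most t + 1 and uses O(1) words per stack frame. All levels share the two vectors. They also share the workspace for Step 3, since that step makes no recursive call.

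Adding every word of x_j to a zero vector recovers x_j. The total space is O(n + M + t) words, and no further I/O is made. ∎
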